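\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=2.5cm,right=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mc{A}}
\newcommand{\G}{\mc{G}}
\newcommand{\K}{\mc{K}}
\newcommand{\V}{\mc{V}}
\newcommand{\GD}{\Gamma_{\mathrm D}}
\newcommand{\kD}{\mathfrak{D}}
\newcommand{\kE}{\mathfrak{E}}
\newcommand{\kH}{\mathfrak{H}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ld}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\dm}{\,dm}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
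\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypS}{Hypothesis $\mathfrak{S}$}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Carleman estimates with intersecting interfaces]{Carleman estimates and null controllability for piecewise Lipschitz conductivities with intersecting interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat equation, in any dimension, with a discontinuous scalar conductivity whose interfaces may meet the boundary, cross each other, and have edges and vertices. The main result is an elliptic Carleman estimate at such junctions, with the same powers of the large parameter as in the smooth case and with no condition on the signs or sizes of the jumps. Its weight satisfies the transmission conditions on all the faces at once. As a first application, we prove null controllability in any time from any open set, under Dirichlet, Neumann or mixed boundary conditions. Secondly, we prove logarithmic decay for the damped wave equation in the same setting. We end with some remarks on the limits of the method.
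\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T>0$, $n\geq2$, and let $\Omega\subset\R^n$ be a bounded connected open set. It is divided into cells by a compact set $\Gamma$ with $\partial\Omega\subset\Gamma\subset\overline\Omega$. Let $\sigma\in W^{1,\infty}(\Omega\setminus\Gamma)$ be bounded from below by a positive constant. Given a closed, possibly empty, set $\GD\subset\partial\Omega$ and a non-empty open set $\omega\subset\Omega$, we consider the controlled heat equation
\begin{align}\label{eq:heat}
\left\{\begin{array}{rl}
y_t-\dv(\sigma\nabla y)=\mathbf 1_\omega v, &\text{ in }(0,T)\times(\Omega\setminus\Gamma),\\
y=0, &\text{ on }(0,T)\times\GD,\\
\sigma\partial_\nu y=0, &\text{ on }(0,T)\times(\partial\Omega\setminus\GD),\\
y(0,\cdot)=y_0, &\text{ in }\Omega.
\end{array}\right.
\end{align}
On each interior face of $\Gamma$, the traces from the two sides are related by the \emph{transmission conditions}
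\begin{align}\label{eq:tc}\tag{TC}
y^+=y^-,\qquad \sigma^+\partial_\nu y^+=\sigma^-\partial_\nu y^-.
\end{align}

This system describes heat conduction in a body made of several materials. When the materials are separated by a smooth closed hypersurface that does not touch $\partial\Omega$, its null controllability is a theorem of Le Rousseau and Robbiano \cite{LRR10}. That assumption leaves out a body made of two pieces glued together, a polyhedral inclusion, a checkerboard, and three materials meeting along a curve. As far as we know, the problem has remained open in these cases, apart from some product geometries. Solutions are in general not piecewise $H^2$ near a junction, and the weights used to cross one face are not suited to the others. In this work we prove null controllability for all curvilinear polyhedral partitions without cusps.

\subsection{Main results}
For a submanifold $F$ of $\R^n$, set $\partial F=\overline F\setminus F$ and $\delta_F(x)=\min\{1,\dist(x,\partial F)\}$, with $\delta_F=1$ if $\partial F=\emptyset$. The following assumption is in force throughout the article.

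\begin{hypS}
The set $\Gamma$ is a finite disjoint union of embedded $C^3$ submanifolds of dimensions between $0$ and $n-1$, called \emph{strata}. Both $\partial\Omega$ and $\GD$ are unions of strata. There is $c>0$ such that, for each stratum $F$:
\begin{enumerate}
\item[(S1)] $\partial F$ is a union of strata of smaller dimension;
\item[(S2)] $\overline F$ is contained in an embedded $C^3$ submanifold $\widetilde F$ with $\dim\widetilde F=\dim F$;
\item[(S3)] if $F'\neq F$ is a stratum with $\dim F'\leq\dim F$, then $\dist(x,F')\geq c\,\delta_F(x)$ for all $x\in F$.
\end{enumerate}
\end{hypS}

\begin{remark}
Condition (S3) says that strata meet at non-zero angles. Two classes of examples are the following.
\begin{itemize}
\item A $C^3$ domain cut by finitely many $C^3$ hypersurfaces which, together with $\partial\Omega$, have linearly independent normals wherever they meet. A stratum consists of the points that lie on a given subfamily and on no other hypersurface. This includes any interface transversal to the boundary.
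\item The image of a finite simplicial mesh under a $C^3$ diffeomorphism of $\R^n$, where $\Gamma$ is the $(n-1)$-skeleton and $\partial\Omega$, $\GD$ are subcomplexes. Any number of cells may share an edge or a vertex, and $\Omega$ may have re-entrant corners and cracks.
\end{itemize}
\end{remark}

Let $\V$ be the closure in $H^1(\Omega)$ of the functions of $H^1(\Omega)$ that vanish near $\GD$. Let $\A$ be the non-negative self-adjoint operator on $L^2(\Omega)$ associated with the form
\begin{align*}
\ka(u,v)=\int_\Omega\sigma\nabla u\cdot\nabla\overline v\,dx,\qquad u,v\in\V.
\end{align*}
System \eqref{eq:heat}--\eqref{eq:tc} is understood as $y'+\A y=\mathbf 1_\omega v$. For $y_0\in L^2(\Omega)$ and $v\in L^2((0,T)\times\omega)$ it has a unique mild solution in $C([0,T],L^2(\Omega))$.

\subsubsection{Carleman estimate}
Let $F$ be a stratum and $x_0\in F$. Lemma \ref{lem:weight} below provides two $C^{1,1}$ functions $f$ and $h$, with gradients tangent to every stratum, such that near $x_0$
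\begin{align*}
f(x)=\dist(x,F)^2+O(\dist(x,F)^3),\qquad h(x)=|x-x_0|^2+O(|x-x_0|^3).
\end{align*}
Our Carleman weight is
\begin{align}\label{eq:psi}
\psi=f^{2/3}-h.
\end{align}

\begin{theorem}\label{thm:carleman}
There exist $R$, $s_0$, $C>0$ such that, for every $u\in\dom(\A)$ vanishing outside $B(x_0,R)$,
\begin{align}\label{ineq:carleman}
s^3\int_\Omega e^{2s\psi}|u|^2dx+s\int_\Omega e^{2s\psi}|\nabla u|^2dx\leq C\int_\Omega e^{2s\psi}|(\A-\ld)u|^2dx
\end{align}
for all $\ld\geq0$ and $s\geq s_0(1+\sqrt\ld)$.
\end{theorem}

This estimate carries information from the complement of $F$ into $F$. An induction over the strata leads to the following global inequality. It matters later that the constant does not depend on the number of components.

\begin{theorem}\label{thm:quc}
Let $\omega\subset\Omega$ be non-empty and open. There exists $C>0$ with the following property. If $N\geq1$, $\ld\geq 0$, $K\geq0$, $G\in L^2(\Omega)$ and $U\in\dom(\A)^N$ satisfy
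\begin{align}\label{eq:diffineq}
|(\A-\ld)U|\leq K|U|+|G|\quad\text{a.e. in }\Omega,
\end{align}
then
\begin{align}\label{ineq:quc}
\norm{U}_{H^1(\Omega)}\leq e^{C(1+\sqrt\ld+K^{2/3})}\big(\norm{G}_{L^2(\Omega)}+\norm{U}_{L^2(\omega)}\big).
\end{align}
\end{theorem}

Neither exponent can be lowered, even for the Laplacian on a disc. For $\ld$ this is shown by whispering gallery modes, and for $K$ by Meshkov's example \cite{Mes92,DZZ08}.

\subsubsection{Null controllability}
Our principal application is the following.

\begin{theorem}\label{thm:control}
Let $\omega\subset\Omega$ be non-empty and open. There exists $C>0$ such that, for every $T>0$ and $y_0\in L^2(\Omega)$, there is a control $v$ with
\begin{align*}
\norm{v}_{L^2((0,T)\times\omega)}\leq Ce^{C/T^2}\norm{y_0}_{L^2(\Omega)}
\end{align*}
for which the solution of \eqref{eq:heat}--\eqref{eq:tc} satisfies $y(T,\cdot)=0$ in $\Omega$.
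\end{theorem}

The set $\omega$ may lie in any one cell, whatever the values of $\sigma$ in the others.

\subsubsection{Logarithmic stabilization}
Let $a\in L^\infty(\Omega)$ be non-negative, and bounded from below by a positive constant on a non-empty open set. Consider the damped wave equation
\begin{align}\label{eq:wave}
w_{tt}+\A w+a(x)w_t=0,\qquad (w,w_t)|_{t=0}=(w_0,w_1).
\end{align}

\begin{theorem}\label{thm:wave}
Suppose that $\A$ is invertible, as is the case when $\GD=\partial\Omega$. There exists $C>0$ such that, for all $(w_0,w_1)\in\dom(\A)\times\V$ and $t\geq0$,
\begin{align*}
\norm{w(t)}_{H^1(\Omega)}+\norm{w_t(t)}_{L^2(\Omega)}\leq\frac{C}{\log(2+t)}\big(\norm{\A w_0}_{L^2(\Omega)}+\norm{w_1}_{H^1(\Omega)}\big).
\end{align*}
\end{theorem}

\subsection{Some comments on the literature}
For regular coefficients, null controllability of the heat equation is due to Lebeau and Robbiano \cite{LR95} and to Fursikov and Imanuvilov \cite{FI96}; see Burq and Moyano \cite{BM23} for Lipschitz coefficients. In one dimension, Alessandrini and Escauriaza \cite{AE08} showed that a bounded measurable $\sigma$ suffices.

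In higher dimension, Doubova, Osses and Puel \cite{DOP02} treated a smooth interior interface under a monotonicity condition on the jump. Le Rousseau and Robbiano \cite{LRR10,LRR11} removed that condition. Local estimates for anisotropic jumps were obtained by Le Rousseau and Lerner \cite{LRL13}, and for piecewise Lipschitz coefficients by Di Cristo, Francini, Lin, Vessella and Wang \cite{DFLVW17} and by Francini and Vessella \cite{FV18}. All these estimates concern points where the interface is a single regular hypersurface away from the boundary. We use \cite{DFLVW17} at such points.

The results closest to Theorem \ref{thm:control} are those of Benabdallah, Dermenjian and Le Rousseau \cite{BDLR11} and of Benabdallah, Dermenjian and Thevenet \cite{BDT13}. There the interface does reach the boundary, and some anisotropy is allowed. However, the domain is a cylinder, the interface is a flat cross-section, and the coefficients have a corresponding block structure. C\^arstea and Wang \cite{CW20} allow a general $C^2$ interface that crosses the domain. Their propagation of smallness up to the boundary is of logarithmic type, which is too weak for the Lebeau--Robbiano method.

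Singular boundaries have been studied for continuous coefficients. We mention the Dirichlet problem on locally star-shaped Lipschitz domains \cite{AEWZ14}, planar domains with a corner or a crack \cite{BSZZ10}, and mixed conditions on a smooth domain \cite{CR14}. The logarithmic decay of damped waves goes back to Lebeau \cite{Leb96} and Burq \cite{Bur98}, and a smooth interface was considered by Bellassoued \cite{Bel03}.

Our starting point is the mechanism used by Loyola \cite{Loy25} for the Korteweg--de Vries equation with a piecewise constant coefficient, which for the heat equation appears in \cite{DOP02}. One asks the weight to satisfy the same transmission conditions as the solution, so that conjugation preserves these conditions. In \cite{Loy25}, the leading interface terms that remain are multiples of the jump in the slope of the weight, and monotonicity of the coefficient gives them a sign. At a junction we cannot impose a sign on every face. We use instead the solution of \eqref{eq:tc} that does not depend on $\sigma$, namely $\partial_\nu\psi^+=\partial_\nu\psi^-=0$. All the interface terms then vanish. Such a weight does not carry information across a face. It does carry it along the faces and into the junction, which is the step that was missing.

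Some other ingredients are borrowed. The exponent $4/3$ of the distance in \eqref{eq:psi} is that of Meshkov \cite{Mes92}. Weights whose gradient vanishes on a singular set were used for inverse-square potentials by Ervedoza \cite{Erv08} and by Biccari and Zuazua \cite{BZ16}. The Rellich identity is proved by the classical method of inner variations. The last step towards observability is Miller's version \cite{Mil10} of the Lebeau--Robbiano argument.

\subsection{Outline of the paper}
Section \ref{S2} justifies the integrations by parts. In Section \ref{S3} we construct the weight and prove Theorem \ref{thm:carleman}. Theorems \ref{thm:quc}, \ref{thm:control} and \ref{thm:wave} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}. Section \ref{S7} lists some questions that remain open. The results quoted from the literature are stated in the appendix.

\subsubsection{Notation}
We write $\Gamma^j$ for the union of the strata of dimension at most $j$, with $\Gamma^{-1}=\emptyset$. This set is compact by (S1). The symbol $\nabla\sigma$ denotes the bounded gradient of $\sigma$ in $\Omega\setminus\Gamma$. We set
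\begin{align*}
dm=\sigma\,dx,\qquad \dv_\sigma X=\dv X+\sigma^{-1}\nabla\sigma\cdot X,\qquad \Delta_\sigma=\dv_\sigma\nabla\quad\text{in }\Omega\setminus\Gamma.
\end{align*}
In particular $\Delta_\sigma u=-\sigma^{-1}\A u$ for $u\in\dom(\A)$. Integrals are over $\Omega$ unless otherwise indicated. In Sections \ref{S2} and \ref{S3} all functions are real valued. This is enough, because \eqref{ineq:carleman} can be summed over real and imaginary parts and over components.

\section{Integration by parts results}\label{S2}

Elements of $\dom(\A)$ may be singular at edges and vertices, so we avoid traces altogether.

\begin{definition}
A vector field $X$ on $\R^n$ is \emph{tangent} if it is Lipschitz, compactly supported, and $X(x)\in T_xF$ for every stratum $F$ and every $x\in F$. A function $\chi\in C^1(\R^n)$ is \emph{adapted} if $\nabla\chi$ is tangent.
\end{definition}

By the chain rule, a smooth function of finitely many adapted functions is adapted.

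\begin{lemma}\label{lem:flow}
The flow $\Phi_t$ of a tangent field preserves each stratum, as well as $\Omega$ and $\Omega\setminus\Gamma$. Moreover, $v\circ\Phi_t\in\V$ for every $v\in\V$.
\end{lemma}

\begin{proof}
We argue by induction on the dimension of the stratum $F$. Let $x\in F$. The field restricts to a continuous vector field on $F$, whose local integral curves are trajectories of $\Phi_t$ by uniqueness in $\R^n$. Hence $\{t:\Phi_t(x)\in F\}$ is open. It is also closed, since the trajectory cannot enter $\partial F$, which is invariant in both time directions by (S1) and the induction hypothesis. Thus $F$ is invariant.

It follows that $\Gamma$, $\GD$ and $\partial\Omega$ are invariant. So is $\Omega$, which is a component of $\R^n\setminus\partial\Omega$. Since $\Phi_t$ is bi-Lipschitz, composition with it is bounded on $H^1(\Omega)$ and preserves the property of vanishing near $\GD$.
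\end{proof}

\begin{proposition}\label{prop:ibp}
Let $X$ be tangent and let $\chi$ be adapted.
\begin{enumerate}
\item For every $w\in W^{1,1}(\Omega\setminus\Gamma)$,
\begin{align}\label{eq:ibp}
\int X\cdot\nabla w\dm=-\int w\dv_\sigma X\dm.
\end{align}
\item If $u\in\dom(\A)$, then $\chi u\in\dom(\A)$ and
\begin{align}\label{eq:leibniz}
\Delta_\sigma(\chi u)=\chi\Delta_\sigma u+2\nabla\chi\cdot\nabla u+u\Delta_\sigma\chi.
\end{align}
\item For every $v\in\dom(\A)$,
\begin{align}\label{eq:rellich}
-2\int(\Delta_\sigma v)\,X\cdot\nabla v\dm=\int\big(2\,(DX\,\nabla v)\cdot\nabla v-(\dv_\sigma X)|\nabla v|^2\big)\dm.
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
The maps $\Phi_t$ are uniformly bi-Lipschitz for $|t|\leq1$. By density of continuous functions, $g\circ\Phi_t\to g$ in $L^p$ as $t\to0$ whenever $g\in L^p$ and $1\leq p<\infty$. We have
\begin{align*}
D\Phi_t-I=\int_0^t(DX\circ\Phi_r)D\Phi_r\,dr,\qquad w\circ\Phi_t-w=\int_0^t(X\cdot\nabla w)\circ\Phi_r\,dr.
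\end{align*}
The second formula holds for $w\in C^\infty(\Omega\setminus\Gamma)$ by Lemma \ref{lem:flow}, and for $w\in W^{1,p}(\Omega\setminus\Gamma)$ by the Meyers--Serrin theorem. Consequently, as $t\to0$,
\begin{align}\label{eq:limits}
\frac{D\Phi_t-I}{t}\to DX,\qquad \frac{\sigma\circ\Phi_t-\sigma}{t}\to X\cdot\nabla\sigma,\qquad \frac{w\circ\Phi_t-w}{t}\to X\cdot\nabla w.
\end{align}
The first two limits hold boundedly and in measure, and the third holds in $L^p(\Omega)$.

The integral $\int((\sigma w)\circ\Phi_t)\det D\Phi_t\,dx$ does not depend on $t$. Differentiating it at $t=0$ gives \eqref{eq:ibp}.

Multiplication by $\chi$ preserves $\V$, and for $\phi\in\V$ we have
\begin{align*}
\ka(\chi u,\phi)=\ka(u,\chi\phi)-2\int\phi\,\nabla\chi\cdot\nabla u\dm+\int\nabla\chi\cdot\nabla(u\phi)\dm.
\end{align*}
By \eqref{eq:ibp}, the last integral equals $-\int u\phi\,\Delta_\sigma\chi\dm$. This proves the second assertion.

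Finally, let $v_t=v\circ\Phi_t\in\V$. A change of variables gives
\begin{align*}
J(t):=\ka(v_t,v_t)=\int(\sigma\circ\Phi_{-t})\,\big|(D\Phi_{-t})^{-\top}\nabla v\big|^2\det D\Phi_{-t}\,dx.
\end{align*}
By \eqref{eq:limits} and dominated convergence, $J'(0)$ exists and equals the right-hand side of \eqref{eq:rellich}. On the other hand,
\begin{align*}
J(t)-J(0)-2\int(\A v)(v_t-v)\,dx=\ka(v_t-v,v_t-v)\geq0.
\end{align*}
The left-hand side is differentiable at $t=0$ and attains its minimum there. Hence $J'(0)=2\int(\A v)\,X\cdot\nabla v\,dx$, which is \eqref{eq:rellich}.
\end{proof}

\section{A Carleman estimate at the junctions}\label{S3}

We begin with the weight. For flat strata the squared distance to $F$ already has a tangent gradient near $x_0$. For curved strata it needs a correction of third order.

\begin{lemma}\label{lem:weight}
Let $F$ be a stratum and $x_0\in F$. Let $Z$ be either $\overline F$ or $\{x_0\}$, and set $d=\dist(\cdot,Z)$. There exists an adapted function $f_Z$ such that, almost everywhere in a neighborhood of $x_0$,
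\begin{align}\label{eq:fZ}
|D^i(f_Z-d^2)|\leq Cd^{3-i},\qquad i=0,1,2.
\end{align}
\end{lemma}

The functions in \eqref{eq:psi} are $f=f_{\overline F}$ and $h=f_{\{x_0\}}$.

\begin{proof}
For a stratum $E$ and $x\in\widetilde E$, let $P_E(x)$ be the orthogonal projection onto the normal space of $\widetilde E$ at $x$. It is of class $C^2$ on $\widetilde E$. On compact subsets of $\widetilde E$, in particular on $\overline E$, it is Lipschitz and satisfies
\begin{align}\label{eq:secondform}
|P_E(x)(x-x')|\leq C|x-x'|^2.
\end{align}

We say that a map $e$ on a subset of $\Gamma$ is \emph{of order two} if
\begin{align}\label{eq:ordertwo}
|e(x)|\leq Cd(x)^2,\qquad |e(x)-e(x')|\leq C\big(d(x)+d(x')\big)|x-x'|.
\end{align}
For any fixed $r>0$, the second bound follows from the first unless $|x-x'|\leq\min\{d(x),r\}$. So only such pairs need to be checked.

Let $\mc W$ be the space of compactly supported $w\in C^{1,1}(\R^n)$ with $|D^iw|\leq Cd^{3-i}$ a.e.\ for $i=0,1,2$. If $w\in\mc W$, then $\nabla w$ has Lipschitz constant $Cd(x)$ on $B(x,d(x))$. Therefore $P_E\nabla w$ is of order two on $\overline E$ for every stratum $E$.

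\medskip
\noindent\emph{Step 1. The initial function.}
Near $x_0$ the nearest point projection $\pi$ onto $Z$ is of class $C^2$, and $\nabla d^2(x)=2(x-\pi(x))$. Choose $B=B(x_0,r)$ so small that this holds in $3B$ and that $3B$ meets only the strata $E$ with $x_0\in\overline E$. By (S1), such a stratum satisfies $E=F$ or $F\subset\partial E$, and so $Z\subset\widetilde E$. We also require that, for these strata, $\widetilde E\cap3B$ lies in the image of a closed ball under a $C^3$ bi-Lipschitz parametrization of a piece of $\widetilde E$.

Let $g=\chi d^2$, where $\chi\in C_c^\infty(B)$ equals $1$ near $x_0$. We claim that $e=P_E\nabla g$ is of order two on $\overline E$ for every stratum $E$. We may suppose that $E$ meets $B$. Applying \eqref{eq:secondform} to $x$ and $\pi(x)$ gives $|e|\leq Cd^2$ on $\widetilde E$. Hence the differential of $e$ along $\widetilde E$ vanishes on $Z$. Since $e$ is $C^2$, comparison of this differential at $x$ and at $\pi(x)$ shows that it is $O(d)$.

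Now let $x,x'\in\overline E$ with $|x-x'|\leq\min\{d(x),r\}$. Either $e(x)=e(x')=0$, or both points lie in $2B$. In the latter case they are joined in $\widetilde E$ by a path of length at most $C|x-x'|$, along which $d\leq Cd(x)$. The claim follows.

\medskip
\noindent\emph{Step 2. The defect on a skeleton.}
For $\dim F\leq j\leq n$ we construct $g_j\in g+\mc W$ whose gradient is tangent to all strata of dimension less than $j$. For $j=\dim F$ we take $g_j=g$, since those strata do not meet $B$.

Suppose that $g_j$ is given, with $j\leq n-1$. Define $e$ on $\Gamma^j$ by $e=0$ on $\Gamma^{j-1}$ and $e=P_E\nabla g_j$ on each stratum $E$ of dimension $j$. The strata in $\partial E$ are submanifolds of $\widetilde E$ to which $\nabla g_j$ is tangent. Thus $e=P_E\nabla g_j$ on all of $\overline E$, and $e$ is of order two there. We claim that, for all $x,x'\in\Gamma^j$,
\begin{align}\label{eq:jet}
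|e(x)-e(x')|\leq C\overline d\,|x-x'|,\qquad |e(x)\cdot(x-x')|\leq C\overline d\,|x-x'|^2,\qquad \overline d:=d(x)+d(x').
\end{align}

For two points of the same stratum, this follows from \eqref{eq:ordertwo} and \eqref{eq:secondform}, because $e(x)$ is a normal vector. For points of different strata it is enough to prove $|e(x)|\leq Cd(x)|x-x'|$ and then exchange $x$ and $x'$. We may assume that $x\in E$ with $\dim E=j$. By (S3), it suffices to show that
\begin{align*}
|e(x)|\leq Cd(x)\delta_E(x).
\end{align*}
If $\delta_E(x)\geq\min\{1,d(x)\}$, this follows from $|e|\leq Cd^2$. Otherwise let $x''\in\partial E$ be nearest to $x$. Then $e(x'')=0$ and $d(x'')\leq2d(x)$, and we apply \eqref{eq:ordertwo} on $\overline E$. This proves \eqref{eq:jet}.

\medskip
\noindent\emph{Step 3. Removing the defect.}
Fix an integer $l_0$ with $2^{-l_0}\geq\max_\Gamma d$. For $l\geq l_0$ let $S_l=\Gamma^j\cap\{d\leq2^{1-l}\}$. By \eqref{eq:jet} and Whitney's theorem (Theorem \ref{app:whitney}), there is $w_l\in C^1(\R^n)$ such that
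\begin{align*}
w_l=0\ \text{ and }\ \nabla w_l=e\ \text{ on }S_l,\qquad \operatorname{Lip}(\nabla w_l)\leq C2^{-l}.
\end{align*}
Since $Z\subset S_l$ and $e=0$ on $Z$, we have $|D^iw_l|\leq C2^{-l}d^{2-i}$ for $i\leq2$.

Take smooth functions $\theta_l$, supported in $\{2^{-l-1}<d<2^{1-l}\}$, with $|D^i\theta_l|\leq C2^{il}$ and $\sum_{l\geq l_0}\theta_l=1$ on $\Gamma\setminus Z$. Then $|D^i(\theta_lw_l)|\leq C2^{-l(3-i)}$ for $i\leq2$. Hence $w=\sum_{l\geq l_0}\theta_lw_l$ converges in $W^{2,\infty}(\R^n)$ and belongs to $\mc W$. As $w_l$ vanishes on $\Gamma^j\cap\supp\theta_l$, we have $\nabla w=e$ on $\Gamma^j$.

The function $g_{j+1}=g_j-w$ has the same gradient as $g_j$ on $\Gamma^{j-1}$, and $P_E\nabla g_{j+1}=0$ on each stratum $E$ of dimension $j$. This completes the induction, and we take $f_Z=g_n$.
\end{proof}

From now on $d=\dist(\cdot,F)$ and $k=n-\dim F\geq1$. Near $x_0$ we have $D^2d^2(x)=2P_F(\pi(x))+O(d)$. By \eqref{eq:fZ}, the unit vector $\bn=\nabla f/|\nabla f|$ is defined there outside $F$, and $\bn=(x-\pi(x))/d+O(d)$. Therefore, almost everywhere in a small ball $B(x_0,R_0)$ with $R_0\leq1$,
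\begin{align}\label{eq:fprop}
\tfrac12d^2\leq f\leq2d^2,\quad |\nabla f|^2=4f+O(d^3),\quad \Delta_\sigma f=2k+O(d),\quad D^2f\geq2\,\bn\otimes\bn-Cd\,I.
\end{align}
The field $\nabla h$ is Lipschitz, and its value at $\pi(x)$ is orthogonal to $x-\pi(x)$. Together with \eqref{eq:fZ}, this gives
\begin{align}\label{eq:hprop}
h\geq\tfrac12|x-x_0|^2,\qquad|\nabla h|\leq C|x-x_0|,\qquad|\bn\cdot\nabla h|\leq Cd
\end{align}
in the same ball.

\subsection{Proof of Theorem \ref{thm:carleman}}
The gradient of $\psi$ is not Lipschitz at $F$, so we regularize it at the scale $s^{-3/4}$. Let $\kappa\geq1$ and set
\begin{align*}
\veps=(\kappa/s)^{3/4},\qquad\vr=(f+\veps^2)^{1/2},\qquad\vp=s(\vr^{4/3}-h).
\end{align*}
We extend $t\mapsto(t+\veps^2)^{1/2}$ from $[0,\infty)$ to a smooth positive function on $\R$. Then $\vr$ and $\vp$ are defined on $\R^n$ and are adapted. In $B(x_0,R_0)$ we have
\begin{align}\label{eq:kappa}
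s\vr^{4/3}\geq\kappa.
\end{align}
We will choose $\kappa$, then $R\leq R_0$, and finally $s_0$, always large enough that $\veps\leq R_0$. Until these choices are made, $C$ is independent of $\kappa$, $R$, $s$, $\ld$ and $u$. The norm $\norm{\cdot}$ and the product $\inn{\cdot,\cdot}$ are those of $L^2(\Omega,dm)$.

\subsubsection{Estimates for the weight}
In $B(x_0,R)$ we compute
\begin{align*}
s^{-1}\nabla\vp=\tfrac23\vr^{-2/3}\nabla f-\nabla h,\qquad
s^{-1}D^2\vp=\tfrac23\vr^{-2/3}\Big(D^2f-\frac{|\nabla f|^2}{3\vr^2}\,\bn\otimes\bn\Big)-D^2h.
\end{align*}
We use \eqref{eq:fprop}, \eqref{eq:hprop} and $d\leq C\vr\leq CR_0$. If $R_0$ is small enough, then
\begin{align}\label{eq:phiprop}
|\nabla\vp|\leq CsR^{1/3},\qquad\bn\cdot\nabla\vp\geq s\vr^{-2/3}\sqrt f,\qquad D^2\vp\geq\tfrac49s\vr^{-2/3}\,\bn\otimes\bn-Cs\,I.
\end{align}
In particular,
\begin{align}\label{eq:phiinf}
D^2\vp(\nabla\vp,\nabla\vp)\geq\tfrac49s^3f\vr^{-2}-Cs^3R^{2/3}.
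\end{align}

The function $\Delta_\sigma\vp$ is only bounded, so it cannot be differentiated. We replace it with
\begin{align*}
b=s\vr^{-2/3}\Big(\frac{4k}{3}-\frac{8f}{9\vr^2}\Big).
\end{align*}
This is a smooth function of $f$, so $\nabla b$ is parallel to $\bn$. By \eqref{eq:fprop},
\begin{align}\label{eq:bprop}
|b-\Delta_\sigma\vp|\leq Cs,\qquad|\nabla b|\leq Cs\vr^{-5/3}.
\end{align}

\subsubsection{Double product term}
Let $v=e^\vp u$. Since $e^{\pm\vp}$ are adapted, Proposition \ref{prop:ibp} shows that $v\in\dom(\A)$. That is, the conjugate function satisfies all the transmission and boundary conditions. By \eqref{eq:leibniz},
\begin{align*}
\mc L_\vp v:=-\sigma^{-1}e^\vp(\A-\ld)u=\mc L_1v+\mc L_2v+(b-\Delta_\sigma\vp)v,
\end{align*}
where
\begin{align*}
\mc L_1v=\Delta_\sigma v+Wv,\qquad\mc L_2v=-2\nabla\vp\cdot\nabla v-bv,\qquad W=|\nabla\vp|^2+\ld\sigma^{-1}.
\end{align*}
Hence
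\begin{align}\label{eq:square}
\norm{\mc L_1v}^2+2\inn{\mc L_1v,\mc L_2v}\leq2\norm{\mc L_\vp v}^2+Cs^2\norm v^2.
\end{align}

Let $I_{ij}$ be the product of the $i$-th term of $\mc L_1v$ with the $j$-th term of $\mc L_2v$. For $I_{11}$ we use \eqref{eq:rellich}, for $I_{12}$ the definition of $\A$, and for $I_{21}$ formula \eqref{eq:ibp} with $w=Wv^2$. This gives
\begin{align*}
I_{11}&=\int\big(2D^2\vp(\nabla v,\nabla v)-\Delta_\sigma\vp\,|\nabla v|^2\big)\dm,&
I_{12}&=\int\big(b|\nabla v|^2+v\,\nabla b\cdot\nabla v\big)\dm,\\
I_{21}&=\int\big(\nabla\vp\cdot\nabla W+W\Delta_\sigma\vp\big)v^2\dm,&
I_{22}&=-\int bWv^2\dm.
\end{align*}
No term supported on $\Gamma$ appears.

\subsubsection{Gathering terms}
Adding the four identities, we find
\begin{multline*}
\inn{\mc L_1v,\mc L_2v}=2\int\big(D^2\vp(\nabla v,\nabla v)+D^2\vp(\nabla\vp,\nabla\vp)v^2\big)\dm+\int v\,\nabla b\cdot\nabla v\dm\\
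+\int(b-\Delta_\sigma\vp)\big(|\nabla v|^2-Wv^2\big)\dm+\ld\int\nabla\vp\cdot\nabla(\sigma^{-1})\,v^2\dm.
\end{multline*}
Write $\partial_\bn v=\bn\cdot\nabla v$. We introduce the dominating terms and the error
\begin{gather*}
\kD_1=s\int\vr^{-2/3}|\partial_\bn v|^2\dm,\qquad\kD_2=s^3\int f\vr^{-2}v^2\dm,\qquad\kD=\kD_1+\kD_2,\\
\kE=s\norm{\nabla v}^2+(s^3R^{2/3}+s\ld)\norm v^2.
\end{gather*}
From \eqref{eq:phiprop}--\eqref{eq:bprop} we obtain
\begin{align}\label{eq:gather}
\inn{\mc L_1v,\mc L_2v}\geq\tfrac89\kD-Cs\int\vr^{-5/3}|v||\partial_\bn v|\dm-C\kE.
\end{align}

\subsubsection{Treatment of the terms near the junction}
The density of $\kD_2$ vanishes on $F$. A Hardy type inequality makes up for this. Set
\begin{align*}
\kH=s^2\int\vr^{-4/3}v^2\dm.
\end{align*}
The field $Y=\vr^{-4/3}\nabla f$ is tangent. For $R_0$ small, \eqref{eq:fprop} gives $|Y|\leq3\vr^{-4/3}\sqrt f$ and
\begin{align*}
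\dv_\sigma Y=\vr^{-4/3}\big(\Delta_\sigma f-\tfrac23\vr^{-2}|\nabla f|^2\big)\geq\vr^{-4/3}\big(1-3f\vr^{-2}\big).
\end{align*}
We apply \eqref{eq:ibp} with $X=Y$ and $w=v^2$. By \eqref{eq:kappa} and the Cauchy--Schwarz inequality,
\begin{align}\label{eq:hardy}
\kH\leq3\kappa^{-1}\kD_2+6s^2\int\vr^{-4/3}\sqrt f\,|v||\partial_\bn v|\dm\leq3\kD_2+6(\kD_1\kD_2)^{1/2}\leq6\kD.
\end{align}

This has two consequences. First, using \eqref{eq:kappa} again,
\begin{align*}
s\int\vr^{-5/3}|v||\partial_\bn v|\dm\leq\kappa^{-1/2}(\kD_1\kH)^{1/2}\leq3\kappa^{-1/2}\kD.
\end{align*}
Second, since $1=f\vr^{-2}+\veps^2\vr^{-2}\leq f\vr^{-2}+\veps^{4/3}\vr^{-4/3}$,
\begin{align*}
s^3\norm v^2\leq\kD_2+\kappa\kH\leq7\kappa\kD.
\end{align*}
We now fix $\kappa$ so large that the middle term of \eqref{eq:gather} is at most $\frac13\kD$ in absolute value. With $c_0=1/(14\kappa)$ we get
\begin{align}\label{eq:lower}
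\inn{\mc L_1v,\mc L_2v}\geq c_0s^3\norm v^2-C\kE.
\end{align}

\subsubsection{Estimates for the lower order terms}
We have $\norm{\nabla v}^2=\int Wv^2\dm-\inn{\mc L_1v,v}$. Therefore
\begin{align}\label{eq:error}
\kE\leq C(s^3R^{2/3}+s\ld)\norm v^2+s\norm{\mc L_1v}\norm v.
\end{align}
Combining \eqref{eq:square}, \eqref{eq:lower} and \eqref{eq:error} with Young's inequality yields
\begin{align*}
\tfrac12\norm{\mc L_1v}^2+\big(2c_0s^3-C(s^3R^{2/3}+s\ld+s^2)\big)\norm v^2\leq2\norm{\mc L_\vp v}^2.
\end{align*}
Choose $R$ small, and then $s_0$ large, so that the coefficient of $\norm v^2$ is at least $c_0s^3$ whenever $s\geq s_0(1+\sqrt\ld)$. Using \eqref{eq:error} once more to bound the gradient, we arrive at
\begin{align}\label{eq:conj}
s^3\norm v^2+s\norm{\nabla v}^2\leq C\norm{\mc L_\vp v}^2.
\end{align}

\subsubsection{Back to the original variable}
In $B(x_0,R)$ we have $e^\vp|\nabla u|\leq|\nabla v|+Cs|v|$. By subadditivity of $t\mapsto t^{2/3}$, we also have
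\begin{align*}
0\leq\vp-s\psi\leq s\veps^{4/3}=\kappa.
\end{align*}
Since $\kappa$ is fixed and $\sigma$ is bounded above and below, \eqref{eq:conj} implies \eqref{ineq:carleman}. \qed

\section{Quantitative unique continuation}\label{S4}

Fix $\omega$. For data as in Theorem \ref{thm:quc} and a measurable set $O\subset\R^n$, write
\begin{align*}
\mu=1+\sqrt\ld+K^{2/3},\qquad\norm U_O^2=\int_{O\cap\Omega}\big(|U|^2+|\nabla U|^2\big)dx.
\end{align*}
In this section no constant depends on $N$, $\ld$, $K$, $G$ or $U$.

\begin{definition}
A set $O$ is \emph{observed} if for every $q>0$ there is $C_q>0$ such that
\begin{align}\label{eq:observed}
\norm U_O\leq e^{C_q\mu}\big(\norm G_{L^2(\Omega)}+\norm U_{L^2(\omega)}\big)+e^{-q\mu}\norm U_\Omega
\end{align}
for all data satisfying \eqref{eq:diffineq}. We denote by $\G$ the open set of points of $\R^n$ that have an observed neighborhood.
\end{definition}

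Since $\mu\geq1$ and $q$ is arbitrary, a finite union of observed sets is observed. Hence so is every compact subset of $\G$. Clearly $\R^n\setminus\overline\Omega\subset\G$. We also have $\omega\subset\G$. Indeed, testing $\A U$ against $\chi^2U$, with $\chi\in C_c^\infty(\omega)$ real, gives the Caccioppoli inequality
\begin{align*}
\norm{\chi\nabla U}_{L^2(\Omega)}\leq C\mu\big(\norm G_{L^2(\Omega)}+\norm U_{L^2(\omega)}\big).
\end{align*}

We will use the following criterion. A set $O$ is observed if there are a compact set $\K\subset\G$ and constants $C,\eta>0$ such that
\begin{align}\label{eq:criterion}
\norm U_O\leq Ce^{Cs}\big(\norm G_{L^2(\Omega)}+\norm U_\K\big)+Ce^{-\eta s}\norm U_\Omega\qquad\text{for all }s\geq C\mu.
\end{align}
To see this, given $q$, take $s=M\mu$ with $M\geq C$ so large that $Ce^{-\eta M\mu}\leq\frac12e^{-q\mu}$. Then apply \eqref{eq:observed} to $\K$ with a parameter $q'$ such that $Ce^{(CM-q')\mu}\leq\frac12e^{-q\mu}$.

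Every point $x_0$ admits adapted cutoff functions, with values in $[0,1]$, equal to $1$ near $x_0$ and with arbitrarily small support. If $x_0\notin\Gamma$, any smooth cutoff supported away from $\Gamma$ will do. If $x_0\in\Gamma$, take $\chi_0(h)$ in $B(x_0,R_0)$ and extend it by zero, where $\chi_0$ is a smooth cutoff near $0\in\R$. Its support is small by \eqref{eq:hprop}.

\subsection{Local propagation}

\begin{lemma}\label{lem:junction}
Let $F$ be a stratum and $x_0\in F$. If $B\setminus F\subset\G$ for some ball $B$ centered at $x_0$, then $x_0\in\G$.
\end{lemma}

\begin{proof}
Let $\chi$ be an adapted cutoff at $x_0$ supported in $B\cap B(x_0,R)$, and set $S=\supp\nabla\chi$. On $S\cap F$ we have $\psi=-h<0$, so $S\cap\{\psi\geq0\}\subset\G$. By compactness, $\K=S\cap\{\psi\geq-2\eta\}$ is contained in $\G$ for some $\eta>0$. Let $O$ be a neighborhood of $x_0$ on which $\chi=1$ and $\psi>-\eta$. By \eqref{eq:leibniz},
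\begin{align}\label{eq:commutator}
|(\A-\ld)(\chi U)|\leq K|\chi U|+\chi|G|+C\,\mathbf 1_S\big(|U|+|\nabla U|\big).
\end{align}
We apply Theorem \ref{thm:carleman} to each component of $\chi U$ and sum. For $s\geq C\mu$, the term containing $K^2$ is absorbed by the term containing $s^3$. Splitting $S$ into $\K$ and $S\setminus\K$, we get
\begin{align*}
e^{-\eta s}\norm U_O\leq Ce^{Cs}\big(\norm G_{L^2(\Omega)}+\norm U_\K\big)+Ce^{-2\eta s}\norm U_\Omega.
\end{align*}
This is \eqref{eq:criterion}.
\end{proof}

\begin{lemma}\label{lem:face}
Let $x_0\in\Omega$, and let $\Sigma$ be a $C^3$ hypersurface through $x_0$. Suppose that, in a neighborhood of $x_0$, the set $\Gamma$ is contained in $\Sigma$ and one of the two open sides of $\Sigma$ is contained in $\G$. Then $x_0\in\G$.
\end{lemma}

\begin{proof}
After a rigid motion, $x_0=0$, $\Sigma$ is locally a graph $\{x_n=\gamma(x')\}$, and the given side is $\{x_n>\gamma(x')\}$. We add a variable $\zeta\in\R$ and consider $\mc P=\partial_\zeta^2+\dv_x(\sigma\nabla_x)$.

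The change of variables $\xi=(\zeta,x')$, $y=x_n-\gamma(x')$ has Jacobian $1$. It turns $\mc P$ into $\dv(A\nabla)$, where $A$ is symmetric, uniformly elliptic, and Lipschitz on each half $\{\pm y>0\}$ of a small cube centered at the origin. We extend $A$ to each half-space by composing it with the nearest point projection onto the corresponding half-cube. Theorem \ref{app:interface} then applies. Near the origin its weight $\phi$ is negative on $\{y\leq0\}$, except at the origin itself.

Let $\chi$ be an adapted cutoff at $x_0$, and let $\chi_1$ be a smooth cutoff at $\zeta=0$. We take both supports small, with $\supp\chi_1\subset(-1,1)$. Set $\mathbf U(\zeta,x)=\chi_1(\zeta)e^{\sqrt\ld\zeta}\chi(x)U(x)$. Then
\begin{align*}
\mc P\mathbf U=e^{\sqrt\ld\zeta}\big(-\chi_1(\A-\ld)(\chi U)+(\chi_1''+2\sqrt\ld\chi_1')\chi U\big).
\end{align*}
As in \eqref{eq:commutator}, on $\supp\chi_1\times\supp\chi$ we have
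\begin{align*}
|\mc P\mathbf U|\leq K|\mathbf U|+Ce^{2\sqrt\ld}\big(|G|+\mathbf 1_{S'}(|U|+|\nabla U|)\big),
\end{align*}
where $S'=(\supp\chi_1'\times\supp\chi)\cup(\supp\chi_1\times\supp\nabla\chi)$.

The compact set $S'$ does not contain the origin. Hence, for small $\eta>0$, the set $S'\cap\{\phi\geq-3\eta\}$ lies in $\{y>0\}$, and its projection $\K$ onto $\R^n_x$ is a compact subset of $\G$. Choose a neighborhood $(-\zeta_0,\zeta_0)\times O$ of the origin on which $\chi_1\chi=1$ and $\phi>-\eta$. We apply Theorem \ref{app:interface} to each component of $\mathbf U$ and absorb the term containing $K$. For $s\geq C\mu$ this gives
\begin{align*}
e^{-\sqrt\ld-\eta s}\norm U_O\leq Ce^{2\sqrt\ld}\Big(e^{Cs}\big(\norm G_{L^2(\Omega)}+\norm U_\K\big)+e^{-3\eta s}\norm U_\Omega\Big).
\end{align*}
If also $\eta s\geq3\sqrt\ld$, then \eqref{eq:criterion} follows.
\end{proof}

\subsection{The global estimate}

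\begin{proof}[Proof of Theorem \ref{thm:quc}]
We show that $\G=\R^n$.

\medskip
\noindent\emph{Step 1. Cells.}
Let $Q$ be a component of $\Omega\setminus\Gamma$ that meets $\G$. If $Q\not\subset\G$, then by connectedness there is an open ball in $Q\cap\G$ whose boundary contains a point of $Q\setminus\G$. This contradicts Lemma \ref{lem:face}, applied with $\Sigma$ the boundary of that ball. So $Q\subset\G$.

\medskip
\noindent\emph{Step 2. Interior faces.}
The open set $\Omega'=\Omega\setminus\Gamma^{n-2}$ is connected, because $\Gamma^{n-2}$ is a closed finite union of submanifolds of codimension at least two. Its open subset $\Omega'\cap\G$ is non-empty, since $\omega\subset\G$.

Let $x_0\in\Omega'$ belong to the closure of $\Omega'\cap\G$. If $x_0\notin\Gamma$, then $x_0\in\G$ by Step 1. Otherwise $\Gamma$ coincides near $x_0$ with a single $C^3$ hypersurface. One of its two local sides meets $\G$, and is therefore contained in $\G$ by Step 1. Lemma \ref{lem:face} gives $x_0\in\G$. Thus $\Omega'\subset\G$, and in particular $\R^n\setminus\Gamma^{n-1}\subset\G$.

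\medskip
\noindent\emph{Step 3. Boundary and junctions.}
Suppose that $\R^n\setminus\Gamma^j\subset\G$ for some $0\leq j\leq n-1$. Let $x_0$ belong to a stratum $F$ of dimension $j$. By (S1), $\Gamma^j$ coincides with $F$ near $x_0$, so Lemma \ref{lem:junction} gives $x_0\in\G$. Hence $\R^n\setminus\Gamma^{j-1}\subset\G$. By descending induction, $\G=\R^n$.

The compact set $\overline\Omega$ is therefore observed. We take $q=1$ in \eqref{eq:observed} and absorb the last term to obtain \eqref{ineq:quc}.
\end{proof}

\section{Null controllability}\label{S5}

In this section $\norm{\cdot}$ is the norm of $L^2(\Omega)$ and $\Pi_\Lambda=\mathbf 1_{[0,\Lambda]}(\A)$. We first observe the low frequencies during a short time, by applying Theorem \ref{thm:quc} to a vector of time derivatives of the solution. We then use the decay of the high frequencies.

\subsection{Observability of the low frequencies}

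\begin{proposition}\label{prop:low}
There exists $C_0\geq1$ such that, for all $\Lambda\geq1$ and all $u$ in the range of $\Pi_\Lambda$,
\begin{align}\label{eq:low}
\norm u^2\leq e^{C_0\Lambda^{2/3}}\int_0^{C_0\Lambda^{-1/3}}\norm{e^{-t\A}u}_{L^2(\omega)}^2\,dt.
\end{align}
\end{proposition}

\begin{proof}
Set $u_i=(2\Lambda)^{-i}\A^iu$, so that $\norm{u_i}\leq2^{-i}\norm u$ and $\A u_i=2\Lambda u_{i+1}$. The vector $U=(u_0,\dots,u_{N-1})$ satisfies
\begin{align*}
|\A U|\leq2\Lambda|U|+2\Lambda|u_N|\quad\text{a.e. in }\Omega.
\end{align*}
Theorem \ref{thm:quc}, with $\ld=0$ and $K=2\Lambda$, gives
\begin{align*}
\norm u\leq e^{C_1\Lambda^{2/3}}\big(2^{-N}\norm u+\norm U_{L^2(\omega)}\big),
\end{align*}
where $C_1$ is independent of $N$ and $\Lambda$. Choose $N=\lceil2C_1\Lambda^{2/3}\rceil+1$. The first term on the right is then absorbed, and
\begin{align}\label{eq:low1}
\norm u\leq2e^{C_1\Lambda^{2/3}}\norm U_{L^2(\omega)}.
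\end{align}

Let $t_\Lambda=N/\Lambda$, and consider the entire function $H(z)=(e^{-zt_\Lambda\A}u)|_\omega$ with values in $L^2(\omega)$. Its norm is at most $e^{2N}\norm u$ for $|z|\leq2$, and $H^{(i)}(0)=(-2N)^iu_i|_\omega$. Since $i!\leq N^i$ for $i<N$, Cauchy's inequalities and Lemma \ref{app:twoconstants} give
\begin{align*}
\norm U_{L^2(\omega)}\leq\sum_{i<N}\frac{i!}{(2N)^i}\sup_{|z|\leq1}\norm{H(z)}_{L^2(\omega)}
\leq4\big(e^{2N}\norm u\big)^{1-\theta}\Big(\frac1{t_\Lambda}\int_0^{t_\Lambda}\norm{e^{-t\A}u}_{L^2(\omega)}^2dt\Big)^{\theta/2}.
\end{align*}
We insert this in \eqref{eq:low1}, divide by $\norm u^{1-\theta}$ and raise to the power $2/\theta$. As $N\leq C\Lambda^{2/3}$ and $\Lambda^{-1}\leq t_\Lambda\leq C\Lambda^{-1/3}$, we obtain \eqref{eq:low}.
\end{proof}

\subsection{The observability inequality}

\begin{proof}[Proof of Theorem \ref{thm:control}]
By the usual duality argument, it suffices to show that $z(t)=e^{-t\A}z_0$ satisfies
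\begin{align}\label{eq:obs}
\norm{z(T)}^2\leq Ce^{C/T^2}\int_0^T\norm{z(t)}_{L^2(\omega)}^2\,dt
\end{align}
for every $z_0\in L^2(\Omega)$. Since $\norm{z(t)}$ is non-increasing, we may assume that $T\leq1$.

Let $M=2C_0+1$, $0<\delta\leq1$ and $\Lambda=(M/\delta)^3$, so that $C_0\Lambda^{-1/3}\leq\delta$. Fix $t\geq0$. For $t'\geq t+\delta$ we have $\norm{(I-\Pi_\Lambda)z(t')}\leq e^{-\Lambda\delta}\norm{z(t)}$. Applying Proposition \ref{prop:low} to $u=\Pi_\Lambda z(t+\delta)$, we obtain
\begin{align*}
\norm{z(t+2\delta)}^2&\leq\norm u^2+e^{-2\Lambda\delta}\norm{z(t)}^2\\
&\leq3e^{C_0M^2/\delta^2}\Big(\int_t^{t+2\delta}\norm{z(t')}_{L^2(\omega)}^2dt'+e^{-2M^3/\delta^2}\norm{z(t)}^2\Big).
\end{align*}
Set $p(\delta)=\frac13e^{-C_0M^2/\delta^2}$. Since $2M^3-4C_0M^2=2M^2>\log3$, we have $e^{-2M^3/\delta^2}\leq p(\delta/2)$. Hence
\begin{align*}
p(\delta)\norm{z(t+2\delta)}^2-p(\delta/2)\norm{z(t)}^2\leq\int_t^{t+2\delta}\norm{z(t')}_{L^2(\omega)}^2dt'.
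\end{align*}
Take $t=2^{-j-1}T$ and $\delta=2^{-j-2}T$, and sum over $j\geq0$. The left-hand sides telescope to $p(T/4)\norm{z(T)}^2$, and \eqref{eq:obs} follows.
\end{proof}

\section{Logarithmic stabilization}\label{S6}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
Since $\A$ is invertible, $\ka$ defines an equivalent norm on $\V$. With this norm, the operator
\begin{align*}
\mc B(u,v)=(v,-\A u-av),\qquad\dom(\mc B)=\dom(\A)\times\V,
\end{align*}
generates a contraction semigroup on $\mc H=\V\times L^2(\Omega)$, which solves \eqref{eq:wave}. Moreover $\mc B$ is invertible, so its resolvent is bounded on a segment $i[-\tau_0,\tau_0]$ with $\tau_0>0$.

Let $\tau\in\R$ with $|\tau|\geq\tau_0$, and suppose that $(i\tau-\mc B)(u,v)=(g_1,g_2)$. Then $v=i\tau u-g_1$ and
\begin{align*}
(\A-\tau^2)u+i\tau au=g:=g_2+(i\tau+a)g_1.
\end{align*}
Multiplying by $\overline u$, integrating and taking imaginary parts, we get $|\tau|\int a|u|^2dx\leq\norm g_{L^2}\norm u_{L^2}$. We apply Theorem \ref{thm:quc} with $\ld=\tau^2$, $K=0$, $G=g-i\tau au$, and $\omega$ an open set on which $a$ has a positive lower bound. This gives
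\begin{align*}
\norm u_{H^1(\Omega)}\leq Ce^{C|\tau|}\big(\norm g_{L^2}+\norm g_{L^2}^{1/2}\norm u_{L^2}^{1/2}\big).
\end{align*}
By Young's inequality, $\norm{(u,v)}_{\mc H}\leq Ce^{C|\tau|}\norm{(g_1,g_2)}_{\mc H}$.

A spectral point of $\mc B$ on $i\R$ would lie on the boundary of the spectrum, and so would be an approximate eigenvalue. The last bound excludes this. Thus $\norm{(i\tau-\mc B)^{-1}}\leq Ce^{C|\tau|}$ for all $\tau\in\R$, and Theorem \ref{app:decay} ends the proof.
\end{proof}

\section{Some further remarks}\label{S7}

\subsection{Cost of the control}
For a smooth interior interface the cost is $e^{C/T}$. We obtain only $e^{C/T^2}$, and we do not know whether junctions really make the control more expensive. The loss comes from Proposition \ref{prop:low}, where the time derivative is treated as a potential. For the same reason, our proof does not cover bounded potentials that depend on time.

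A real potential $V\in L^\infty(\Omega)$ causes no difficulty. After adding a constant we may assume $V\geq0$. Section \ref{S5} then applies to $\A+V$, with $K=2\Lambda+\norm V_{L^\infty}$.

\subsection{Hypotheses on the Carleman estimate}
Condition (S3) enters only through \eqref{eq:jet}. It excludes cusps, such as the one formed by two tangent inclusions, and we leave that case open. We also use that the conductivity is scalar, since this is what allows one gradient field to have zero conormal component on both sides of every face. General anisotropic jumps at a junction seem to require a different weight.

\appendix
\section{Toolbox}

We use the following special case of Whitney's extension theorem.

\begin{theorem}[{\cite[Chapter VI, Theorem 4]{Ste70}}]\label{app:whitney}
Let $S\subset\R^n$ be closed, and let $e:S\to\R^n$ satisfy
\begin{align*}
|e(x)|\leq M,\qquad|e(x)-e(x')|\leq M|x-x'|,\qquad|e(x)\cdot(x-x')|\leq M|x-x'|^2
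\end{align*}
for all $x,x'\in S$. Then there is $w\in C^1(\R^n)$ with $w=0$ and $\nabla w=e$ on $S$, and with $\operatorname{Lip}(\nabla w)\leq C_nM$. The constant $C_n$ depends only on $n$.
\end{theorem}

The next result is the Carleman estimate across one flat interface. Points of $\R^{n+1}$ are written $(\xi,y)\in\R^n\times\R$.

\begin{theorem}[{\cite[Theorem 2.1]{DFLVW17}}]\label{app:interface}
Let $A$ be a real symmetric matrix field on $\R^{n+1}$ that is bounded, uniformly elliptic, and Lipschitz on each half-space $\{\pm y>0\}$. There exist positive constants $\alpha_+,\alpha_-,\beta,\beta',r,s_1,C$ such that, with
\begin{align*}
\phi(\xi,y)=\alpha_\pm y+\beta y^2-\beta'|\xi|^2\qquad\text{for }\pm y\geq0,
\end{align*}
the inequality
\begin{align*}
s^3\norm{e^{s\phi}w}_{L^2}^2+s\norm{e^{s\phi}\nabla w}_{L^2}^2\leq C\norm{e^{s\phi}\dv(A\nabla w)}_{L^2}^2
\end{align*}
holds for all $s\geq s_1$ and all $w\in H^1(\R^{n+1})$ supported in $B(0,r)$ with $\dv(A\nabla w)\in L^2(\R^{n+1})$.
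\end{theorem}

\begin{remark}
In \cite{DFLVW17} the weight contains a small scaling parameter, which we have fixed. The estimate is stated there for functions that are smooth up to $\{y=0\}$ from each side, and its right-hand side includes weighted $H^{3/2}$ and $H^{1/2}$ norms of the jumps of $w$ and of its conormal derivative. A function $w$ as above belongs to $H^2$ on each half-space, by tangential difference quotients and the equation, and both of its jumps vanish. Our statement follows by approximation in $H^2$ on each side, with $s$ fixed.
\end{remark}

\begin{lemma}\label{app:twoconstants}
There is $\theta\in(0,1)$ such that every entire function $H$ with values in a Hilbert space, and with $\norm{H(z)}\leq M$ for $|z|\leq2$, satisfies
\begin{align*}
\sup_{|z|\leq1}\norm{H(z)}\leq2M^{1-\theta}\norm H_{L^2(0,1)}^\theta.
\end{align*}
\end{lemma}

\begin{proof}
The function $\log\norm H$ is subharmonic. In $\{|z|<2\}\setminus[0,1]$, the harmonic measure of $[0,1]$ is at least some $2\theta\in(0,1)$ on the closed unit disc. Hence $\norm{H(z)}\leq M^{1-2\theta}\sup_{[0,1]}\norm H^{2\theta}$ for $|z|\leq1$. By Cauchy's inequality, $\norm{H'}\leq M$ on $[0,1]$. Therefore
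\begin{align*}
\sup_{[0,1]}\norm H^2\leq\norm H_{L^2(0,1)}^2+2\norm H_{L^2(0,1)}\norm{H'}_{L^2(0,1)}\leq3M\norm H_{L^2(0,1)},
\end{align*}
and the result follows.
\end{proof}

\begin{theorem}[{\cite{Bur98}, \cite[Theorem 1.5]{BD08}}]\label{app:decay}
Let $\mc B$ generate a bounded strongly continuous semigroup on a Hilbert space. Suppose that $i\R$ lies in the resolvent set of $\mc B$ and that $\norm{(i\tau-\mc B)^{-1}}\leq Ce^{C|\tau|}$ for $\tau\in\R$. Then there is $C'>0$ such that $\norm{e^{t\mc B}\mc B^{-1}}\leq C'/\log(2+t)$ for all $t\geq0$.
\end{theorem}

\end{document}
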